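\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\Delta}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{OpenProblem}{Open Problem}
\numberwithin{equation}{section}

\begin{document}

\title[A Harnack type inequality for supercritical equations]
{A Harnack type inequality and blow-up analysis\\ for supercritical Liouville type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
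We prove a Harnack type inequality for nonnegative solutions of
\[
-\D u=\la f(u)\qquad\text{in }\Om\subset\R^2,
\]
where $f$ grows faster than the Trudinger--Moser rate, as do $e^{u^p}$ with $p>2$ and $e^{e^u}$. We then describe the blow-up of solutions with no assumption on symmetry, energy or boundary values. Unless the solutions diverge everywhere, the blow-up points are isolated, each one carries an infinite tower of singular Liouville bubbles, and the solutions converge strongly in $H^1_{loc}$ to a singular solution. This picture was previously known for radial solutions. As a consequence, on any smooth bounded planar domain, solutions of the Dirichlet problem with bounded Morse index are uniformly bounded. The role of symmetry is taken by the isoperimetric differential inequality on superlevel sets which underlies the sharp ``$\sup+\inf$'' inequalities of Chen--Lin and Cosentino.
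\end{abstract}

\maketitle

\section{Introduction}

This paper deals with nonnegative classical solutions of
\begin{equation}\label{eq}
-\D u=\la f(u)\qquad\text{in }\Om,
\end{equation}
where $\Om\subset\R^2$ is a domain, $\la>0$, and $f\in C^1([0,\infty))$ is nonnegative. We always assume that for large $t$ we have $f(t)=e^{g(t)}$, with $g\in C^2$, $g'>0$, and
\begin{equation}\label{F}
\lim_{t\to\infty}g(t)=+\infty,\qquad
\lim_{t\to\infty}\frac{g(t)g''(t)}{g'(t)^2}=\eta\in\big(\tfrac12,1\big].
\end{equation}
The model is $f(t)=t^ke^{t^p}$ with $p>2$, for which $\eta=1-\frac1p$. Iterated exponentials such as $e^{e^t}$ have $\eta=1$. The excluded value $\eta=\frac12$ is the critical growth of the Trudinger--Moser inequality, so \eqref{eq} is the planar counterpart of the Sobolev supercritical equations in higher dimension.

Let us recall what is known up to the critical growth. For the Liouville equation, $f(t)=e^t$, blow-up is described by the theorems of Nagasaki--Suzuki (\cite{NS}), Brezis--Merle (\cite{BM}) and Li--Shafrir (\cite{LS}). A basic tool there is the ``$\sup+\inf$'' inequality (\cite{Sh}, \cite{BLS}). Chen and Lin (\cite{CL}) derived its sharp form from a differential inequality for the mass of superlevel sets, and Cosentino (\cite{Co}) carried that method over to conical singularities of negative order; see also \cite{BC}. For growth $e^{t^p}$ with $1\le p\le2$, sequences of bounded energy develop finitely many isolated bubbles (\cite{Dr}, \cite{DT}, \cite{DMMT}, \cite{MMT}). For $p=2$, the energy bound was recently shown to hold automatically on simply connected domains (\cite{HWZ}, \cite{CLPZ}).

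Beyond the critical growth, the blow-up results we know of concern radial solutions and rely on ordinary differential equations. They go back to Atkinson--Peletier (\cite{AP}) and McLeod--McLeod (\cite{McL}). Radial singular solutions are studied in \cite{GG} and \cite{FIRT}. Naimen (\cite{Na}) discovered that solutions blowing up in a disc contain an \emph{infinite} sequence of concentric bubbles, and computed their parameters. Kumagai (\cite{Ku}) proved that in a disc a bound on the Morse index implies a uniform bound, and that the branch of solutions has infinitely many turning points, as in the diagram of Joseph and Lundgren (\cite{JL}).

The problem addressed here is whether this picture survives without radial symmetry. The usual approach, which counts blow-up points by the mass or energy that they absorb, is not available: in the radial examples a blow-up point absorbs neither. Thus it is not even clear that the blow-up set is discrete.

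\medskip

Our first result is the following Harnack type inequality.

\begin{theorem}\label{harnack}
Assume \eqref{F}. For every compact set $A\subset\Om$ there exists $C=C(f,A,\Om)$ such that every nonnegative solution of \eqref{eq} satisfies
\begin{equation}\label{H}
\sup_Au\le C\big(1+\inf_Au\big),\qquad\text{provided}\quad \la f\Big(C\big(1+\inf_Au\big)\Big)\le1 .
\end{equation}
\end{theorem}

For the Liouville equation a large supremum forces the infimum down. Here it forces the infimum up, to a height comparable with $f^{-1}(1/\la)$. The statement is false for $\eta=\frac12$, and the proviso cannot be removed; see Section \ref{remarks}.

The next two theorems solve the problem stated above.

\begin{theorem}\label{alternative}
Assume \eqref{F}, and let $u_n\ge0$ solve \eqref{eq} with $\la=\la_n$ bounded. Along a subsequence, one of the following holds.
\begin{itemize}
\item[(a)] $u_n$ is locally uniformly bounded in $\Om$.
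\item[(b)] $u_n\to+\infty$ locally uniformly in $\Om$, and $\la_n\to0$.
\item[(c)] $\la_n\to\la_*>0$, and there are a nonempty set $S\subset\Om$ without accumulation points in $\Om$ and a function $u_*$ such that
\[
u_n\to u_*\ \text{ in }C^2_{loc}(\Om\setminus S)\cap H^1_{loc}(\Om),\qquad f(u_n)\to f(u_*)\ \text{ in }L^1_{loc}(\Om).
\]
\end{itemize}
In case {\rm(c)}, for each $z\in S$ there are $\delta,C>0$ such that, for large $n$, $u_n$ has exactly one critical point $x_n$ in $B_\delta(z)$. Moreover $x_n\to z$, $\rho_n:=(\la_nf'(u_n(x_n)))^{-1/2}\to0$, and
\begin{equation}\label{twosided}
\frac1C\log\frac1{\rho_n+|x-x_n|}\le g(u_n(x))\le2\log\frac1{\rho_n+|x-x_n|}+C\qquad\text{in }B_\delta(z).
\end{equation}
Finally, the oscillation of $g(u_n)$ on $\pa B_{r_n}(x_n)$ tends to $0$ whenever $r_n\to0$.
\end{theorem}

In particular, $u_*$ is a weak solution which is singular exactly on $S$. For $a\in(0,2]$ let
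\[
V_a(y)=\log\frac{2a^2|y|^{a-2}}{(1+|y|^a)^2},\qquad\text{so that}\qquad-\D V_a=e^{V_a}+2\pi(2-a)\delta_0\quad\text{in }\R^2.
\]
Set $a_1=2$, and define $\xi_k\in(0,1)$ and $a_{k+1}\in(0,2)$ by
\begin{equation}\label{rec}
\frac1{1-\xi_k}\int_{\xi_k}^1s^{-\eta}\,ds=1+\frac{a_k}2,\qquad a_{k+1}=2-(2+a_k)\,\xi_k^{\eta}.
\end{equation}
These numbers are well defined. Indeed, the mean of $s^{-\eta}$ on $[\xi,1]$ is less than $\xi^{-\eta}$, and it decreases from $\frac1{1-\eta}\in(2,\infty]$ to $1$ as $\xi$ goes from $0$ to $1$. Up to notation, \eqref{rec} is the recurrence found in the radial case in \cite{Na}.

The Morse index of $u$ is the largest dimension of a space of compactly supported Lipschitz functions on which $\int(|\nabla\varphi|^2-\la f'(u)\varphi^2)$ is negative definite.

\begin{theorem}\label{tower}
In case {\rm(c)}, let $z\in S$. Along a subsequence, for every $k\ge1$ there are radii $r_{k,n}\to0$, with $r_{1,n}=\sqrt8\,\rho_n$, such that
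\[
\frac{\log r_{k+1,n}}{\log r_{k,n}}\to\xi_k,\qquad
\log\Big(\la_nr_{k,n}^2f'\big(u_n(x_n+r_{k,n}\,\cdot\,)\big)\Big)\to V_{a_k}\quad\text{in }C^1_{loc}(\R^2\setminus\{0\}).
\]
In particular, the Morse index of $u_n$ tends to infinity.
\end{theorem}

We apply these results to the Dirichlet problem
\begin{equation}\label{dir}
-\D u=\la f(u),\quad u>0\quad\text{in }\Om,\qquad u=0\quad\text{on }\pa\Om .
\end{equation}

\begin{corollary}\label{dirichlet}
Let $\Om$ be smooth and bounded, and let $f$ be nondecreasing and satisfy \eqref{F}.
\begin{itemize}
\item[(i)] Let $(\la_n,u_n)$ solve \eqref{dir} with $\la_n$ bounded and $\|u_n\|_\infty\to\infty$. Then the Morse index of $u_n$ tends to infinity. Along a subsequence, either {\rm(c)} holds, with $S$ finite and $u_n\to u_*$ in $H^1_0(\Om)$, or {\rm(b)} holds and $\Om$ is not simply connected.
\item[(ii)] If $f(0)>0$, the continuum of solutions issuing from $(0,0)$ contains degenerate solutions of arbitrarily large $L^\infty$ norm. If $\Om$ is also simply connected, this continuum accumulates at an unbounded weak solution $u_*\in H^1_0(\Om)$, with $\la_*>0$.
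\end{itemize}
\end{corollary}

This extends the Morse index bound of \cite{Ku} from the disc to all smooth domains. For bounds of this kind in dimensions $3$ to $9$, see Dancer (\cite{Da}) and Figalli--Zhang (\cite{FZ}).

\medskip

We now outline the proof. Let $F(t)=\int_0^tf$ and $d\mu=\la f(u)\,dx$. The idea that we take from \cite{CL} and \cite{Co} is that the isoperimetric inequality yields a differential inequality for the mass of superlevel sets. We write it as the monotonicity of the defect
\[
\mathcal D(\omega)=\mu(\omega)^2-8\pi\la\int_\omega\big(F(u)-F(t)\big)\,dx
\]
of a component $\omega$ of $\{u>t\}$. Instead of using it to bound the mass from below, we use the fact that $\mathcal D(\omega)\ge2\mu(\omega_1)\mu(\omega_2)$ if $\omega$ splits at higher levels into pieces $\omega_1,\omega_2$. The argument has three steps.
\begin{itemize}
\item[(I)] The Pohozaev identity shows that a small disc carries mass at most $C/g'(U)$, where $U$ is the mean of $u$ on its boundary.
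\item[(II)] The same identity shows that $\mathcal D$ is negligible at small scales. Hence a superlevel set cannot split into two pieces which both have mass of order $1/g'(U)$.
\item[(III)] Because $\eta>\frac12$, the mass around a peak of $u$ is of order $1/g'(U)$ at \emph{every} scale, up to the distance from the next peak. By (II), two peaks cannot be close, however different their heights are.
\end{itemize}
Playing the isoperimetric inequality against the Pohozaev identity is an idea of P.-L. Lions (\cite{Li}). The symmetrized form of the identity is familiar from vortex dynamics (\cite{Sc}), and the selection of peaks and of a closest pair follows Schoen (\cite{Schoen}).

Steps (I), (II) and (III) occupy Sections \ref{mass}, \ref{split} and \ref{peaks}, the last of which ends with the proof of Theorem \ref{harnack}. Theorems \ref{alternative} and \ref{tower} are proved in Section \ref{blowup}. Section \ref{remarks} contains some remarks and an open problem, and Section \ref{example} an example and the proof of Corollary \ref{dirichlet}. Elementary properties of $f$ and the results quoted from the literature are collected in the appendix.

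\section{An estimate for the local mass}\label{mass}

Fix $\eta'\in(\frac12,\eta)$ and $t_0>0$ such that $f=e^g$, $g\ge1$, $g'>0$ and $\eta'\le gg''/(g')^2\le2$ on $[t_0,\infty)$. Put $\ka=1/g'$ there, and extend $g$ and $\ka$ to $[0,t_0]$ by their values at $t_0$. Let
\[
q=e^g/\ka,\qquad\text{so that }q=f'\text{ on }[t_0,\infty).
\]
Then $g$ is convex, $g$ and $q$ are nondecreasing, and $\ka$ is nonincreasing. We refer to properties (P1)--(P4) of Lemma \ref{prop-f} in the appendix.

In Sections \ref{mass}--\ref{peaks}, $u\ge0$ solves \eqref{eq} in a neighbourhood of $\overline B_4$, with $0<\la\le1$. The constants $c,C>0$ depend only on $f$, unless otherwise stated. We set
\[
m=1+\int_{B_4}u\,dx,\qquad d\mu=\la f(u)\mathbf 1_{B_3}\,dx .
\]
Testing the equation with a cutoff gives $\mu(B_3)\le Cm$, and then $\int_{B_3}\la F(u)\le Cm$ by (P2). Hence
\begin{equation}\label{rep}
u(x)=\frac1{2\pi}\int\log\frac1{|x-y|}\,d\mu(y)+H(x),\qquad|\nabla H|\le Cm\ \text{ in }B_{5/2},
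\end{equation}
where $H$ is harmonic in $B_3$. For a smooth vector field $X$ supported in $B_{5/2}$ we have $\int\la F(u)\dive X=-\int X\cdot\nabla u\,d\mu$. Inserting \eqref{rep} and symmetrizing, we obtain the Pohozaev identity
\begin{equation}\label{poh}
\iint K_X(y,z)\,d\mu(y)\,d\mu(z)=4\pi\int\la F(u)\dive X\,dx+4\pi\int X\cdot\nabla H\,d\mu,
\end{equation}
where $K_X(y,z)=(X(y)-X(z))\cdot(y-z)/|y-z|^2$.

For $x\in\overline B_1$ and $0<r\le1$, let $U(x,r)$ be the mean of $u$ on $\pa B_r(x)$, and let
\[
M(x,r)=\mu(B_r(x)),\quad b(x,r)=\min_{\overline B_r(x)}u,\quad J(x,r)=\int\min\Big\{1,\frac r{|y-x|}\Big\}\,d\mu(y).
\]
We omit $x$ when it is understood. Note that $M\le J$ and $rU'(r)=-M(r)/2\pi$.

\begin{proposition}\label{massprop}
There is $C_0=C_0(f)$ with the following property. Let
\[
r_*=\min\big\{\tfrac12,\,(\ka(C_0m)/m)^8\big\}.
\]
Then, for $x\in\overline B_1$ and $0<r\le r_*$,
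\begin{align}
J(r)+\ka(b(r))+mr^{1/8}&\le C\ka(U(r)),\label{m1}\\
U(r)-b(r)&\le C\ka(U(r)),\label{m2}\\
\min_{r\le t\le2r}\ \max_{\pa B_t(x)}u&\le U(r)+C\ka(U(r)),\label{m3}\\
U(r)&\le Cm+C\log(r_*/r).\label{m4}
\end{align}
\end{proposition}

\begin{proof}
We use coordinates centred at $x$. For $0<r\le1$ define
\[
N(r)=\max\Big\{mr^{1/8},\ \max_{r\le t\le1}(r/t)^{1/8}\ka(b(t))\Big\},
\]
so that $N(t)\le(t/r)^{1/8}N(r)$ for $r\le t\le1$.

\emph{Step 1: $J(r)\le CN(r)$.} Take $X(y)=\chi(y)\,y\,(r^2+|y|^2)^{-1/4}$, where $\chi$ is a cutoff equal to $1$ on $B_1$ and supported in $B_{3/2}$. In $B_1$ the matrix $DX$ is symmetric and at least $\frac12(r^2+|y|^2)^{-1/4}$ times the identity. Thus $K_X(y,z)\ge c\max\{r,|y|,|z|\}^{-1/2}$ for $y,z\in B_1$, while $|K_X|\le C$ for all other pairs. Also $|X|\le C$ and $|\dive X|\le C\max\{r,|y|\}^{-1/2}$. For $s\le1$,
\[
\max\{r,s\}^{-1/2}=1+\frac12\int_r^1\mathbf 1_{\{s<t\}}\,t^{-3/2}\,dt,
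\]
and by (P2), $\int_{B_t}\la F(u)\le C\ka(b(t))M(t)+Ct^2$. Therefore \eqref{poh} gives
\[
\int_r^1M(t)^2\,t^{-3/2}\,dt\le C\int_r^1\ka(b(t))M(t)\,t^{-3/2}\,dt+Cm^2 .
\]
By Young's inequality and the definition of $N$,
\[
\int_r^1M(t)^2\,t^{-3/2}\,dt\le C\int_r^1\ka(b(t))^2\,t^{-3/2}\,dt+Cm^2\le CN(r)^2r^{-1/2}.
\]
Since $M$ is nondecreasing, $M(r)\le CN(r)$ for $r\le\frac12$. For $r\ge\frac12$ this follows from $\mu(\R^2)\le Cm$. Finally,
\[
J(r)\le r\int_r^1M(t)\,t^{-2}\,dt+Cmr\le CN(r).
\]

\emph{Step 2: oscillation.} For $|z|=t\le1$, \eqref{rep} gives
\[
u(z)-U(t)=\frac1{2\pi}\int\log\frac{\max\{t,|y|\}}{|z-y|}\,d\mu(y)+O(mt).
\]
The integrand is at least $-\min\{1,t/|y|\}$. As $u$ is superharmonic, it follows that
\begin{equation}\label{osc}
U(t)-b(t)\le CN(t).
\end{equation}
The integrand is at most $\log\big(\max\{t,|y|\}/|t-|y||\big)$, whose mean over $t\in[r,2r]$ is at most $C\min\{1,r/|y|\}$. So, if $r\le\frac12$, there is $t\in[r,2r]$ with $\max_{\pa B_t}u\le U(r)+CN(r)$.

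\emph{Step 3: comparison of $N$ with $\ka(U)$.} Suppose first that $N(r)=mr^{1/8}$. Then $M(t)\le Cmt^{1/8}$ on $[r,1]$, and so $U(r)\le U(1)+Cm\le C_0m$. This defines $C_0\ge1$; note that $U(1)\le m$ by superharmonicity.

Otherwise $N(r)=(r/t)^{1/8}\ka(b(t))$ for some $t\in[r,1]$. Then $N(s)\le(s/t)^{1/8}\ka(b(t))$ for $s\in[r,t]$. Step 1 and \eqref{osc} give $U(r)\le b(t)+C\ka(b(t))$, and by (P3),
\[
N(r)\le\ka(b(t))\le C\ka(U(r)).
\]
If $r\le r_*$, then in the first case too we have $N(r)\le\ka(C_0m)\le\ka(U(r))$. This proves \eqref{m1}--\eqref{m3}.

For any $r\le1$ with $U(r)>C_0m$ we are in the second case, so $M(r)\le C\ka(C_0m)$. Integrating, $U(r)\le C_0m+C\ka(C_0m)\log(1/r)$ for all $r\le1$. Since $\ka$ is bounded and $\ka(C_0m)\log(1/r_*)\le Cm$, we get \eqref{m4}.
\end{proof}

By \eqref{m1} we have $|r\frac d{dr}g(U)|\le C$, that is,
\begin{equation}\label{slow}
0\le g(U(r))-g(U(t))\le C\log(t/r)\qquad\text{for }0<r\le t\le r_* .
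\end{equation}

\section{Superlevel sets do not split}\label{split}

We begin with the differential inequality of \cite{CL} and \cite{Co}, in the form that we need. If $t\ge t_0$ and $W\Subset B_3$ is a union of components of $\{u>t\}$, we set
\[
\mathcal D(W)=\mu(W)^2-8\pi\la\int_W\big(F(u)-F(t)\big)\,dx .
\]

\begin{lemma}\label{iso}
Let $t_0\le t\le t'\le t''$. Let $\omega\Subset B_3$ be a component of $\{u>t\}$, and let $\omega_1,\omega_2\subset\omega$ be disjoint components of $\{u>t'\}$ and $\{u>t''\}$ respectively. Then
\[
\mathcal D(\omega)\ge2\mu(\omega_1)\mu(\omega_2).
\]
\end{lemma}

\begin{proof}
Let $W$ be as above. For $s\ge t$ put $W_s=W\cap\{u>s\}$, $\mathcal A(s)=|W_s|$ and $\mathcal M(s)=\mu(W_s)$. Since $\D u<0$ in $W$, the critical set of $u$ in $W$ has measure zero. By the coarea formula, $\mathcal A$ and $\mathcal M$ are absolutely continuous and $\mathcal M'=\la f(s)\mathcal A'$. For almost every $s$, Sard's lemma, the divergence theorem, the Cauchy--Schwarz inequality and the isoperimetric inequality give
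\[
-\mathcal A'(s)\mathcal M(s)=\int_{\pa W_s}\frac{dl}{|\nabla u|}\int_{\pa W_s}|\nabla u|\,dl\ge|\pa W_s|^2\ge4\pi\mathcal A(s).
\]
Thus $-(\mathcal M^2)'\ge8\pi\la f\mathcal A$. Since $\mathcal D(W_s)=\mathcal M(s)^2-8\pi\la\int_s^\infty f\mathcal A$, the function $s\mapsto\mathcal D(W_s)$ is nonincreasing. It vanishes for large $s$, so it is nonnegative.

Now write $\omega\cap\{u>t'\}$ as the disjoint union of $\omega_1$ and a set $W\supset\omega_2$. Then
\[
\mathcal D(\omega)\ge\mathcal D(\omega_1\cup W)=\mathcal D(\omega_1)+\mathcal D(W)+2\mu(\omega_1)\mu(W)\ge2\mu(\omega_1)\mu(\omega_2).\qedhere
\]
\end{proof}

Consider a sequence of solutions $u_n$ as in Section \ref{mass}; the numbers $m_n$ need not be bounded. We drop the index $n$ from $U,M,J,b$. We say that $(x_n,r_n)$, with $x_n\in\overline B_1$, is a \emph{blow-up scale} if
\[
r_n/r_{*,n}\to0\qquad\text{and}\qquad U(x_n,r_n)\to\infty .
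\]
We then write $\ka_n=\ka(U(r_n))$. By \eqref{slow}, \eqref{m2} and Lemma \ref{prop-f}, for every fixed $L>0$ the pair $(x_n,Lr_n)$ is again a blow-up scale, and
\begin{equation}\label{samek}
\ka(U(Lr_n))/\ka_n\to1,\qquad\ka(b(Lr_n))/\ka_n\to1 .
\end{equation}
Let $\nu_n$ and $\sigma_n$ be the images of $\ka_n^{-1}\mu_n$ and $\ka_n^{-2}\la_nF(u_n)\mathbf 1_{B_3}dx$ under the map $x\mapsto(x-x_n)/r_n$. By \eqref{m1}, \eqref{samek} and (P2), along a subsequence they converge vaguely to measures $\nu$ and $\sigma$ with $\sigma\le\nu$ and $\nu(\R^2)\le C$.

\begin{lemma}\label{limitpoh}
We have $\nu(\R^2)^2=8\pi\sigma(\R^2)$. In particular, at every blow-up scale,
\[
M(r_n)\le(8\pi+o(1))\,\ka_n .
\]
\end{lemma}

\begin{proof}
Use \eqref{poh} with $X(x)=(x-x_n)\chi\big(\frac{x-x_n}{Lr_n}\big)$, where $\chi=1$ on $B_1$ and $\chi=0$ outside $B_2$. In the rescaled variables, for $|y|\le|z|$, the kernel equals $1$ if $|z|<L$, vanishes if $|y|\ge2L$, and is bounded by $CL/|z|$ otherwise. Hence
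\begin{multline*}
\big|\nu_n(B_L)^2-8\pi\sigma_n(B_L)\big|\le C\nu_n(B_{2L})\int_{|z|\ge L}\frac L{|z|}\,d\nu_n\\
+C\sigma_n(B_{2L}\setminus B_L)+CL\,\frac{m_nr_n}{\ka_n}\,\nu_n(B_{2L}).
\end{multline*}
The last term tends to $0$ by \eqref{m1}. For fixed $L'>L$ and large $n$, the region $|z|\ge L'$ contributes to the integral at most $LJ(L'r_n)/(L'\ka_n)\le CL/L'$. So the upper limit of the right hand side is at most $C\nu(\{|z|\ge L\})$. Letting $L\to\infty$ through values with $\nu(\pa B_L)=0$ proves the identity. Since $\sigma\le\nu$, it implies $\nu(\R^2)\le8\pi$.
\end{proof}

\begin{lemma}\label{closed}
For each $\tau>0$ there is $L(\tau)\ge2$, depending only on $\tau$ and $f$, with the following property. If $(x_n,r_n)$ is a blow-up scale and $M(r_n)\ge\tau\ka_n$, then for large $n$ the component of $\{u_n>b(r_n)-\ka_n\}$ which contains $B_{r_n}(x_n)$ lies in $B_{L(\tau)r_n}(x_n)$.
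\end{lemma}

\begin{proof}
Fix $L\ge2$. By \eqref{m3}, \eqref{samek} and \eqref{m2}, for large $n$ there is a circle centred at $x_n$, with radius in $[Lr_n/2,Lr_n]$, on which
\[
u_n\le U(Lr_n/2)+C\ka_n\le b(r_n)+\Big(C-\frac\tau{2\pi}\log\frac L2\Big)\ka_n .
\]
Here $C$ does not depend on $L$. Choose $L$ so that the bracket is less than $-1$.
\end{proof}

\begin{proposition}\label{nosplit}
Let $(x_n,r_n)$ be a blow-up scale, and let $\omega_{1,n},\omega_{2,n}\subset B_{r_n}(x_n)$ be disjoint components of two superlevel sets of $u_n$. Then
\[
\mu_n(\omega_{1,n})\,\mu_n(\omega_{2,n})=o(\ka_n^2).
\]
\end{proposition}

\begin{proof}
Suppose that along a subsequence the product is at least $\tau^2\ka_n^2$, with $\tau>0$. Then $M(r_n)\ge2\tau\ka_n$. Fix $\ell>1$ and apply Lemma \ref{closed} at the scale $(x_n,\ell r_n)$. We find a level $s_n<b(\ell r_n)$, with $s_n\to\infty$, and a component $\omega_n$ of $\{u_n>s_n\}$ such that
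\[
B_{\ell r_n}(x_n)\subset\omega_n\subset B_{L\ell r_n}(x_n).
\]
Here $L=L(\tau)$ does not depend on $\ell$. The levels of $\omega_{1,n}$ and $\omega_{2,n}$ are at least $b(r_n)>s_n$, so Lemma \ref{iso} yields
\[
2\tau^2\ka_n^2\le M(L\ell r_n)^2-8\pi\int_{B_{\ell r_n}(x_n)}\la_nF(u_n)\,dx+8\pi^2(L\ell r_n)^2\la_nF(s_n).
\]
As $F$ is nondecreasing and $u_n>s_n$ in $B_{\ell r_n}(x_n)$, the last term is at most $CL^2\ka_n^2\,\sigma_n(B_\ell\setminus B_{\ell/2})$. Passing to the limit,
\[
2\tau^2\le\nu(\R^2)^2-8\pi\sigma(B_\ell)+CL^2\sigma(\{|y|\ge\ell/2\}).
\]
By Lemma \ref{limitpoh}, the right hand side tends to $0$ as $\ell\to\infty$. This is a contradiction.
\end{proof}

\section{Separation of peaks and the Harnack type inequality}\label{peaks}

\subsection{The mass around a peak}
Define the length
\[
\rho(x)=\big(\la q(u(x))\big)^{-1/2}.
\]
Let $t_1=t_1(f)>t_0$ be a large number, to be fixed in the next lemma.

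\begin{definition}
Let $\Lambda\ge1$. A point $x\in\overline B_1$ is a $(\Lambda,d)$-peak if $u(x)\ge t_1$, $2\rho(x)\le d\le r_*$, and
\[
\la q(u(y))\le\min\big\{4\rho(x)^{-2},\ \Lambda|y-x|^{-2}\big\}\qquad\text{for all }y\in B_d(x).
\]
\end{definition}

For such a point we write $\rho=\rho(x)$ and $T(r)=\log\big(\Lambda\ka(0)/(\la r^2)\big)$. Since $e^g\le\ka(0)q$, we have
\begin{equation}\label{upper}
1\le g(U(r))\le T(r)\qquad\text{for }0<r<d .
\end{equation}

\begin{lemma}\label{core}
There is an absolute constant $c_1>0$ such that every $(\Lambda,d)$-peak satisfies
\begin{equation}\label{c1}
M(\rho)\ge c_1\ka(U(\rho)),\qquad g(U(\rho))\ge T(\rho)-2\log T(\rho)-C_\Lambda .
\end{equation}
Moreover, for $0<r\le d/2$,
\begin{equation}\label{grad}
r\max_{\pa B_r(x)}|\nabla u|\le C_\Lambda\ka(U(r)),\qquad rM'(r)\le C_\Lambda\la r^2e^{g(U(r))}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma=u(x)$ and $v(y)=(u(x+\rho y)-\gamma)/\ka(\gamma)$ for $y\in B_2$. From $q(u)\le4q(\gamma)$ we get $g(u)\le g(\gamma)+\log4$, and so $v\le\log4$ by convexity. If $t_1$ is large, we also have $0\le-\D v=f(u)/f(\gamma)\le4$. As $v(0)=0$, the Harnack inequality gives $v\ge-C_1$ on $\overline B_1$, with $C_1$ absolute.

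Take $t_1$ so large that $\gamma-C_1\ka(\gamma)\ge t_0$ and $\ka(\gamma-C_1\ka(\gamma))\le2\ka(\gamma)$. By convexity, $g(u)\ge g(\gamma)-C_1$ on $\overline B_\rho(x)$. Hence
\[
M(\rho)\ge\pi e^{-C_1}\ka(\gamma)\ge\tfrac\pi2e^{-C_1}\ka(U(\rho)).
\]
The second inequality in \eqref{c1} follows from $g(U(\rho))\ge g(\gamma)-C_1$, from the identity $T(\rho)=g(\gamma)+\log(\Lambda\ka(0)/\ka(\gamma))$, and from (P1).

Let $|z-x|=r\le d/2$. In $B_{r/2}(z)$ we have
\[
\la f(u)\le C\ka(u)\la q(u)\le C_\Lambda\ka(b(2r))\,r^{-2}\le C_\Lambda\ka(U(r))\,r^{-2},
\]
by \eqref{m1}, \eqref{slow} and (P1). Differentiating \eqref{rep} and treating $B_{r/2}(z)$ separately, we find $r|\nabla u(z)|\le C_\Lambda\ka(U(r))+CJ(r)+Cmr$. With \eqref{m1}, this is the first estimate in \eqref{grad}. It implies $u\le U(r)+C_\Lambda\ka(U(r))$ on $\pa B_r(x)$, and the second estimate follows from (P2) and (P3).
\end{proof}

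The next proposition is where the assumption $\eta>\frac12$ enters.

\begin{proposition}\label{lower}
There are $c_2,c_3\in(0,1)$, depending on $f$ and $\Lambda$, such that every $(\Lambda,d)$-peak satisfies
\[
g(U(r))\ge c_2T(r),\qquad M(r)\ge c_3\,\ka(U(r))\qquad\text{for }\rho\le r\le d/2 .
\]
\end{proposition}

\begin{proof}
Since $\eta>\frac12$, we can fix $\xi\in(0,1)$ with $\int_\xi^1s^{-\eta}ds>2$. Suppose that the first inequality fails. Then there is a sequence of solutions, peaks and radii $r$ along which $g(U(r))/T(r)\to0$; we omit its index. In particular $T(\rho)\ge T(r)\to\infty$.

By \eqref{c1}, the inequality $g(U)\ge T-\sqrt T$ eventually holds at $\rho$. Let $r_0$ be the largest radius in $[\rho,r]$ at which it holds, and put $g_0=g(U(r_0))$ and $\ka_0=\ka(U(r_0))$. Then $g_0\to\infty$ and $T(r_0)/g_0\to1$. Since $g(U(r))=o(g_0)$, there is $r_1\in(r_0,r)$ with $g(U(r_1))=\xi g_0$. By \eqref{slow} and \eqref{upper},
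\[
c\,g_0\le\log\frac{r_1}{r_0}=\frac{T(r_0)-T(r_1)}2\le\Big(\frac12+o(1)\Big)g_0 .
\]
Thus $(x,r_0)$ is a blow-up scale, and $M(r_0)\le(8\pi+o(1))\ka_0$ by Lemma \ref{limitpoh}.

On $(r_0,r_1]$ we have $T\ge\xi g_0$ and $g(U)<T-\sqrt T$. By \eqref{grad}, it follows that $tM'(t)\le C_\Lambda e^{-\sqrt{\xi g_0}}$ there. As $\ka_0\ge cg_0^{-2}$, we deduce $M(r_1)-M(r_0)=o(\ka_0)$. Therefore
\[
U(r_0)-U(r_1)\le\frac{M(r_1)}{2\pi}\log\frac{r_1}{r_0}\le(2+o(1))\,\ka_0g_0 .
\]
By (P4), the left hand side equals $\big(\int_\xi^1s^{-\eta}ds+o(1)\big)\ka_0g_0$. This contradicts the choice of $\xi$.

For the second inequality, define $r'<r$ by $T(r')=2T(r)/c_2$. If $r'<\rho$, then $g(U(\rho))\le T(r')\le2c_2^{-2}g(U(r))$. By \eqref{c1} and (P1),
\[
M(r)\ge c_1\ka(U(\rho))\ge\tfrac14c_1c_2^4\,\ka(U(r)).
\]
If $r'\ge\rho$, then $g(U(r'))\ge2T(r)\ge2g(U(r))$. Using (P1) again,
\[
\frac14\ka(U(r))\,g(U(r))\le U(r')-U(r)\le\frac{M(r)}{2\pi}\log\frac r{r'}\le\frac{M(r)\,g(U(r))}{2\pi c_2^2}.\qedhere
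\]
\end{proof}

\subsection{Selection and separation of the peaks}
Fix $R=R(f)$ with $R\ge6L(c_1)$ and $R^2>q(t_1)$, and let $B=B_{r_*}(0)$. We choose points $x_1,x_2,\dots$ in $B$ as follows. Given $P_k=\{x_1,\dots,x_k\}$, with $P_0=\emptyset$, we maximize
\[
\dist(x,P_k\cup\pa B)/\rho(x)
\]
over $\overline B$. If the maximum exceeds $2R$, we call a maximum point $x_{k+1}$; otherwise we stop.

Write $\rho_i=\rho(x_i)$. By maximality, $\rho\ge\rho_i/2$ on $B_{R\rho_i}(x_i)$. For $j<i$ we have $|x_i-x_j|>2R\rho_i$. We also have $|x_i-x_j|\ge R\rho_j$, since otherwise $\rho_i\ge\rho_j/2$, which contradicts the previous inequality. As $\rho$ is bounded below on $\overline B$, the process ends with a finite, possibly empty, set $P$ such that
\begin{equation}\label{select}
|x_i-x_j|\ge R\max\{\rho_i,\rho_j\}\quad(i\ne j),\qquad\dist(x,P\cup\pa B)\le2R\rho(x)\quad(x\in B).
\end{equation}
Put $d_i=\frac12\dist\big(x_i,(P\setminus\{x_i\})\cup\pa B\big)$, so that $R\rho_i/2\le d_i\le r_*$. In particular $q(u(x_i))\ge R^2$. These properties show that each $x_i$ is a $(4R^2,d_i)$-peak.

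\begin{proposition}\label{separation}
There is $\ep_0=\ep_0(f)\in(0,1)$ such that $|x_i-x_j|\ge\ep_0\dist(x_i,\pa B)$ for all $i\ne j$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of solutions along which the minimum $\ep$ of $|x_i-x_j|/\dist(x_i,\pa B)$ tends to $0$. Relabel so that it is attained at $(x_1,x_2)$, and let $D=|x_1-x_2|$. Then $D/r_*\to0$. By minimality, $d_1\ge D/2$ and $d_2\ge(1-\ep)D/2$, so eventually $d_1,d_2\ge D/3$.

Let $c_3$ be given by Proposition \ref{lower} for $\Lambda=4R^2$. For $i=1,2$ set
\[
s_i=\max\Big\{\rho_i,\ \frac D{6L(c_3)}\Big\}\le\frac D6\le\frac{d_i}2 .
\]
Proposition \ref{lower} gives $U(x_i,s_i)\to\infty$, so $(x_i,s_i)$ is a blow-up scale. Passing to a subsequence, we may assume that each maximum is always attained by the same term.

If $s_i=\rho_i$, we apply Lemma \ref{closed} with $\tau=c_1$, using \eqref{c1} and $L(c_1)\rho_i\le L(c_1)D/R\le D/6$. Otherwise we apply it with $\tau=c_3$, using Proposition \ref{lower}. In both cases we obtain a component $\omega_i\subset B_{D/6}(x_i)$ of a superlevel set with $\mu(\omega_i)\ge c\,\ka(U(x_i,s_i))$.

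The sets $\omega_1,\omega_2$ are disjoint and lie in $B_{2D}(x_1)$. Since $D/s_i$ is bounded, \eqref{slow}, (P1) and \eqref{m1} give
\[
\ka(U(x_i,s_i))\ge c\,\ka(U(x_i,3D))\ge c\,\ka(b(x_i,3D))\ge c\,\ka(U(x_1,2D)),
\]
where the last step uses $B_{2D}(x_1)\subset B_{3D}(x_i)$. This contradicts Proposition \ref{nosplit} at the blow-up scale $(x_1,2D)$.
\end{proof}

\subsection{Proof of Theorem \ref{harnack}}
We first claim that, in the setting of Section \ref{mass},
\begin{equation}\label{dich}
\text{either}\quad u(0)\le Cm\qquad\text{or}\quad\log(1/\la)\le Cg(Cm).
\end{equation}
If $P\cap B_{r_*/2}=\emptyset$, then \eqref{select} gives $\la f(u)\le C\la q(u)\le Cr_*^{-2}$ in $B_{r_*/4}$. Hence $u(0)\le U(0,r_*/4)+C\le Cm$ by \eqref{m4}. If some $x_i$ lies in $B_{r_*/2}$, then $d_i\ge\ep_0r_*/4$ by Proposition \ref{separation}. By Proposition \ref{lower} and \eqref{m4},
\[
c_2T(d_i/2)\le g(U(x_i,d_i/2))\le g(Cm).
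\]
Since $T\ge\log(1/\la)-C$ and $g\ge1$, this proves \eqref{dich}.

By convexity, $g(Lt)\ge\frac L2g(t)$ for $L\ge1$ whenever $g(t)\ge2g(0)$. So the second case of \eqref{dich} implies that $\la f(t)>1$ for all $t\ge C'm$, with $C'=C'(f)$.

Now let $u$ be as in the theorem. If $C$ is large, the proviso in \eqref{H} forces $\la\le1$. Let $x_0\in A$ and $s=\min\{1,\frac15\dist(A,\pa\Om)\}$. The function $u(x_0+s\,\cdot)$ solves \eqref{eq} near $\overline B_4$, with parameter $\la s^2\le\la$. By the weak Harnack inequality for nonnegative superharmonic functions, the corresponding number $m$ is at most $C(A,\Om)(1+\inf_Au)$. For $C$ large, the proviso therefore excludes the second case of \eqref{dich}, and the first case gives $u(x_0)\le C(1+\inf_Au)$. \qed

\section{Blow-up analysis}\label{blowup}

\subsection{Proof of Theorem \ref{alternative}}
Suppose first that $u_n\to\infty$ locally uniformly. On a fixed disc, $\la_n\inf(f(u_n)/u_n)$ is at most the first Dirichlet eigenvalue. Since $f(t)/t\to\infty$, we get $\la_n\to0$, which is (b).

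Otherwise, by the weak Harnack inequality, a subsequence is bounded in $L^1_{loc}(\Om)$. After a translation and a fixed dilation, near any given point we are in the setting of Section \ref{mass} with $m_n$ bounded. Thus $r_{*,n}\ge\bar r>0$, and $\bar r$ can be chosen locally uniformly in $\Om$.

By Proposition \ref{separation}, the number of selected peaks in $B_{r_{*,n}/2}$ is bounded, and each has $d_i\ge\ep_0\bar r/4$. Along a subsequence these peaks and their lengths $\rho_i$ converge. By \eqref{select} and the definition of a peak, $u_n$ is locally bounded in $B_{\bar r/4}$ away from the limits of the peaks with $\rho_i\to0$. A countable covering and a diagonal argument give a set $S$ of such limits, without accumulation points in $\Om$, outside which $u_n$ is locally bounded.

If $S=\emptyset$ we have (a). Assume that $S\ne\emptyset$. Along a subsequence, $\la_n\to\la_*$ and $u_n\to u_*$ in $C^2_{loc}(\Om\setminus S)$. By Theorem \ref{harnack}, $\la_*>0$.

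Fix $z\in S$, and a selected peak $x_i\to z$ with $\rho_i\to0$. Let $x_n$ maximize $u_n$ on $\overline B_{d_i}(x_i)$, and let $\rho_n=\rho(x_n)\le\rho_i$. Then $|x_n-x_i|\le2R\rho_n$. Distinguishing the cases $|y-x_n|\le4R\rho_n$ and $|y-x_n|>4R\rho_n$, we see that $x_n$ is a $(16R^2,d)$-peak for large $n$, with $d>0$ fixed. From now on all radial quantities are centred at $x_n$, and constants may depend on the sequence.

The upper bound in \eqref{twosided} follows from the definition of a peak and from $\la_*>0$. The lower bound follows, for small $\delta$, from Proposition \ref{lower} and \eqref{m2}.

Let $\gamma_n=u_n(x_n)$. The functions $(u_n(x_n+\rho_ny)-\gamma_n)/\ka(\gamma_n)$ are nonpositive, vanish at $0$ and have bounded Laplacian. By (P3), \eqref{m1} and elliptic estimates, every subsequence has a further subsequence converging in $C^2_{loc}(\R^2)$ to a solution of $-\D v=e^v$ with finite mass. By Proposition \ref{classif},
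\begin{equation}\label{top}
\frac{u_n(x_n+\rho_ny)-\gamma_n}{\ka(\gamma_n)}\to-2\log\Big(1+\frac{|y|^2}8\Big)\qquad\text{in }C^2_{loc}(\R^2).
\end{equation}

By Proposition \ref{lower} and (P1), $\ka(U(t))\le C(\log\frac1t)^{-\eta'}$ for $\rho_n\le t\le\delta$. Using \eqref{m1}, \eqref{grad} and \eqref{top}, we get for fixed small $r$ and large $n$
\[
M(r)\le C\big(\log\tfrac1r\big)^{-\eta'},\qquad
\int_{B_r(x_n)}|\nabla u_n|^2\le C\ka(\gamma_n)^2+C\int_0^r\big(\log\tfrac1t\big)^{-2\eta'}\frac{dt}t .
\]
Since $2\eta'>1$ and $\ka(\gamma_n)\to0$, neither mass nor energy concentrates at $z$. This gives the convergence in $L^1_{loc}$ and $H^1_{loc}$ stated in (c).

To deal with the intermediate scales, let
\[
E(r)=\la_nr^2q(U(r))\le C,\qquad\theta(r)=\frac{M(r)}{2\pi\ka(U(r))}\le C .
\]

\begin{lemma}\label{profile}
Let $r_n\to0$ with $r_n/\rho_n\to\infty$, and let $v_n(y)=(u_n(x_n+r_ny)-U(r_n))/\ka_n$. Along a subsequence, $E(r_n)\to E_\infty$ and $v_n\to v$ in $C^1_{loc}(\R^2\setminus\{0\})$, and
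\[
\beta:=\lim_{t\to0}\lim_{n\to\infty}\theta(tr_n)>0 .
\]
If $E_\infty=0$, then $v=-\beta\log|y|$. If $E_\infty>0$, then $\beta<2$ and $v(y)+\log E_\infty=V_{2-\beta}(y/\ell)-2\log\ell$ for some $\ell>0$.
\end{lemma}

\begin{proof}
By Proposition \ref{lower}, $(x_n,r_n)$ is a blow-up scale. The function $v_n$ has zero mean on $\pa B_1$. By \eqref{grad} and \eqref{samek}, $|\nabla v_n|\le C/|y|$ on any bounded set for large $n$, with $C$ independent of the set. Moreover
\[
-\D v_n=E(r_n)\,f(U(r_n)+\ka_nv_n)/f(U(r_n)).
\]
By (P3), a subsequence converges in $C^1_{loc}(\R^2\setminus\{0\})\cap L^1_{loc}(\R^2)$, and
\[
-\D v=\nu=E_\infty e^v+2\pi\beta\delta_0,\qquad\nu(\R^2)<\infty .
\]
Proposition \ref{lower} gives $2\pi\beta\ge c_3$. Let $w=v+\beta\log|y|$. If $E_\infty=0$, then $w$ is harmonic in $\R^2$ and its gradient tends to $0$ at infinity, so $w=0$. If $E_\infty>0$, then $w$ is superharmonic, hence locally bounded below. As $|y|^{-\beta}e^w$ is integrable, $\beta<2$, and Proposition \ref{classif} applies.
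\end{proof}

In both cases $v$ is radial and $\nabla v$ does not vanish. Together with \eqref{top} and (P3), this shows that the oscillation of $g(u_n)$ on $\pa B_{r_n}(x_n)$ tends to $0$ whenever $r_n\to0$.

Finally, suppose that along a subsequence there are critical points $z_n\ne x_n$ with $|z_n-x_n|\to0$. If $|z_n-x_n|/\rho_n$ is unbounded, this contradicts Lemma \ref{profile}. If it is bounded, it contradicts \eqref{top}, whose limit has a unique and nondegenerate critical point. So, for small $\delta$ and large $n$, $x_n$ is the only critical point in $B_\delta(z)$. \qed

\subsection{Proof of Theorem \ref{tower}}
For $k=1$ the convergence is \eqref{top}. Assume that it holds for some $k$, and write $a=a_k$, $\xi=\xi_k$, $\tilde a=a_{k+1}$. For $\rho_n\le r\le d/2$ with $U(r)>t_0$, a direct computation, \eqref{grad} and Proposition \ref{lower} give
\begin{equation}\label{ode}
r(\log E)'=2-\big(1-\ka'(U)\big)\theta,\qquad0\le r(\log M)'\le CE .
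\end{equation}
Recall that $\ka'(t)\to0$ as $t\to\infty$. Also, by (P1) and $\la_*>0$,
\begin{equation}\label{logE}
\log E(r)=g(U(r))+2\log r+O\big(1+\log g(U(r))\big).
\end{equation}

As $n\to\infty$, we have $\theta(Lr_{k,n})\to-LV_a'(L)$ and $E(Lr_{k,n})\to L^2e^{V_a(L)}$. These limits tend to $2+a$ and $0$ as $L\to\infty$. So we can take $r'=L_nr_{k,n}$, with $L_n\to\infty$ slowly, such that $\theta(r')\to2+a$, $E(r')\to0$, and both $\log L_n$ and $\log E(r')$ are $o(|\log r_{k,n}|)$. Put
\[
g_0=g(U(r')),\qquad\zeta(r)=g(U(r))/g_0,\qquad\ep_n=E(r')^{1/2}+1/g_0 .
\]
By \eqref{logE}, $g_0=(2+o(1))|\log r_{k,n}|$. In particular $\ep_n\to0$.

\emph{Step 1: the neck.} Let $r''$ be the first radius $r>r'$ at which either $\int_{r'}^rE\,\frac{dt}t=\ep_n$ or $\zeta(r)=\xi/2$. It exists because $U(\delta)$ is bounded. On $[r',r'']$ we have $M=(1+o(1))M(r')$ by \eqref{ode}. Hence, by (P4), uniformly on this interval,
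\[
\theta=(2+a)\zeta^\eta+o(1),\qquad\log\frac r{r'}=g_0\Big(\frac1{2+a}\int_\zeta^1s^{-\eta}ds+o(1)\Big),
\]
and consequently
\[
\log E=g_0\big(h(\zeta)+o(1)\big),\qquad h(\zeta):=\zeta-1+\frac2{2+a}\int_\zeta^1s^{-\eta}ds .
\]
The function $h$ is strictly convex and vanishes at $\xi$ and at $1$. So it is negative on $(\xi,1)$ and positive on $(0,\xi)$. Since $E\le C$, we get $\zeta(r'')\ge\xi-o(1)$. Therefore $\int_{r'}^{r''}E\,\frac{dt}t=\ep_n$.

Fix a small $\ep>0$. Where $\zeta\ge1-\ep$, we have $r(\log E)'\le-a/4$, so this part of the integral is at most $CE(r')=o(\ep_n)$. Where $\xi+\ep\le\zeta\le1-\ep$, we have $E\le e^{-cg_0}$, so this part is at most $Cg_0e^{-cg_0}=o(\ep_n)$. As $\ep$ is arbitrary,
\[
\zeta(r'')\to\xi,\qquad\theta(r'')\to(2+a)\xi^\eta=2-\tilde a .
\]
On the remaining part, where $\zeta\le\xi+\ep$, we have $\tilde a/4\le r(\log E)'\le2$. Its integral is $(1-o(1))\ep_n$, and $E\le e^{-cg_0}$ at its left end. It follows that $c\,\ep_n\le E(r'')\le C\ep_n$.

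\emph{Step 2: the next bubble.} Fix a small $\ep_1>0$. Let $r^+$ be the first radius after $r''$ at which $E=\ep_1$, or $\theta=2-\tilde a/2$, or $\zeta=\xi/2$. On $[r'',r^+]$ we still have $\tilde a/4\le r(\log E)'\le2$. Thus $\log(r^+/r'')\le C\log g_0$, and $\zeta=\xi+o(1)$ there by \eqref{slow}. Also $\int_{r''}^rE\,\frac{dt}t\le CE(r)$. By \eqref{ode} and (P4),
\begin{equation}\label{theta}
2-\tilde a-o(1)\le\theta(r)\le(2-\tilde a)e^{CE(r)}+o(1)\qquad\text{on }[r'',r^+],
\end{equation}
with $C$ independent of $\ep_1$. If $\ep_1$ is small, this forces $E(r^+)=\ep_1$. Since $E(r'')\to0$, we have $r^+/r''\to\infty$. By \eqref{logE}, $\log r^+/\log r_{k,n}\to\xi$.

Apply Lemma \ref{profile} at the scale $r^+$. We have $E_\infty=\ep_1$ and $E(tr^+)\le\ep_1t^{\tilde a/4}$ for fixed $t<1$, so \eqref{theta} gives $\beta=2-\tilde a$. By (P3),
\[
\log\Big(\la_n(r^+)^2f'\big(u_n(x_n+r^+y)\big)\Big)\to v+\log E_\infty\qquad\text{in }C^1_{loc}(\R^2\setminus\{0\}).
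\]
Thus $r_{k+1,n}=\ell r^+$ has the required properties. A diagonal subsequence works for all $k$.

\emph{Step 3: the Morse index.} Using logarithmic cutoffs at $0$ and at infinity, choose $\varphi_k\in C_c^\infty(\R^2\setminus\{0\})$ with $\int|\nabla\varphi_k|^2<\int e^{V_{a_k}}\varphi_k^2$. Given $j$, for large $n$ the functions $\varphi_k((\cdot-x_n)/r_{k,n})$, $k\le j$, have disjoint supports, and the quadratic form of $u_n$ is negative on each of them. So the index is at least $j$. \qed

\section{Remarks and open problem}\label{remarks}

\begin{remark}\rm
The restriction $\eta>\frac12$ is sharp. The function $f(t)=te^{t^2}$ has $\eta=\frac12$, and in the unit disc there are solutions of \eqref{dir} with $\la_n\to0$, $u_n(0)\to\infty$, $u_n\to0$ away from the origin and $\int|\nabla u_n|^2\to4\pi$ (\cite{MM}). They violate both Theorem \ref{harnack} and Theorem \ref{alternative}.
\end{remark}

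\begin{remark}\rm
The proviso in \eqref{H} cannot be dropped, because case (c) does occur by Corollary \ref{dirichlet}. On the other hand, it only excludes infima within a constant factor of the largest possible ones. Indeed, if $A$ is a disc and $I=\inf_Au$ is large, then $\la f(I)/I$ is at most the first Dirichlet eigenvalue of $A$, and so $\la f(I/2)\le1$.
\end{remark}

\begin{remark}\rm
Conical singularities of negative order, which are prescribed in \cite{Co}, arise here spontaneously. At the scale of one bubble, the inner bubbles form a point mass $2\pi\beta$, that is, a conical point of order $\alpha=-\beta/2\in(-1,0)$. The bubble has mass $4\pi(2-\beta)=8\pi(1+\alpha)$, which is the minimal total curvature appearing in \cite{Co} for a constant potential. Since Lemma \ref{iso} is applied before passing to the limit, the classical isoperimetric inequality does the work done there by Huber's inequality.
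\end{remark}

Corollary \ref{dirichlet} gives infinitely many degenerate solutions. It does not show that they are turning points, nor that the branch oscillates around $\la_*$.

\begin{OpenProblem}
Let $\Om$ be smooth, bounded and simply connected, and let $f(t)=e^{t^p}$ with $p>2$. Is there a value of $\la$ for which \eqref{dir} has infinitely many classical solutions?
\end{OpenProblem}

\section{An explicit example and the Dirichlet problem}\label{example}

For $f(t)=e^{t^3}$ we have $\eta=\frac23$. With $s=\xi_1^{1/3}$, the first equation in \eqref{rec} becomes $1+s+s^2=\frac32$. Hence
\[
\xi_1=\Big(\frac{\sqrt3-1}2\Big)^3,\qquad a_2=2-4s^2=2\sqrt3-2 .
\]
So, in any domain, at each point of $S$ the top bubble of height $\gamma_n$ is surrounded by a second one, of height $\big(\frac{\sqrt3-1}2+o(1)\big)\gamma_n$, with a conical point of order $\sqrt3-2$.

\begin{proof}[Proof of Corollary \ref{dirichlet}]
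(i) Apply Theorem \ref{alternative}. In cases (a) and (c), we can choose a small $\delta'>0$ such that $\{\dist(\cdot,\pa\Om)=\delta'\}$ contains no blow-up point. By Proposition \ref{boundary}, $u_n$ is then bounded on $\{\dist(\cdot,\pa\Om)\le\delta'\}$. This excludes (a). In case (c) it shows that $S$ is finite and that $u_n\to u_*$ in $H^1_0(\Om)$. The index diverges by Theorem \ref{tower}.

Consider case (b). Since $\|u_n\|_{L^1}\le C\int_\Om\la_nf(u_n)$, the total mass diverges. By Proposition \ref{boundary} and the monotonicity of $f$, the total mass is at most a constant times the mass of a fixed compact set $K\subset\Om$. On $K$ we have $f'(u_n)\ge f(u_n)/\ka(0)$ for large $n$, so $\int_K\la_nf'(u_n)\to\infty$.

Given $j$, apply Proposition \ref{annuli} to the measure $\la_nf'(u_n)\mathbf 1_K\,dx$. For each annulus $A_i$, take a Lipschitz function with values in $[0,1]$ which equals $1$ on $A_i$, vanishes outside $2A_i$, and has Dirichlet integral bounded by an absolute constant. Multiply it by a fixed cutoff in $C_c^\infty(\Om)$ equal to $1$ on $K$. As $f'\ge0$, for large $n$ the quadratic form is negative on each of these $j$ disjointly supported functions. So the index diverges in case (b) too. The argument applies to every subsequence, hence to the whole sequence.

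If $\Om$ is simply connected, the mass is bounded by the following known argument (see \cite{Ba}). Let $\Phi$ be a Riemann map of $\Om$ onto the unit disc. The holomorphic vector field $X=\Phi/\Phi'$ is smooth on $\overline\Om$ and satisfies $X\cdot\mathbf n=1/|\Phi'|>0$ on $\pa\Om$, where $\mathbf n$ is the outer normal. The Pohozaev identity reads
\[
\frac12\int_{\pa\Om}|\nabla u_n|^2\,X\cdot\mathbf n\,dl=\int_\Om\la_nF(u_n)\dive X\,dx .
\]
By the Cauchy--Schwarz inequality and (P2), $\big(\int\la_nf(u_n)\big)^2\le C\big(1+\int\la_nf(u_n)\big)$. So (b) cannot occur.

(ii) Let $\mathcal C$ be the component of $(0,0)$ in the set of nonnegative solutions in $[0,\infty)\times C(\overline\Om)$. By the global continuation theorem for the compact equation $u=\la(-\D)^{-1}f(u^+)$ (\cite{Ra}), $\mathcal C$ is unbounded. Its bounded closed subsets are compact. Since $f(t)\ge ct$, the parameter $\la$ is bounded on $\mathcal C$. So (i) applies to a sequence in $\mathcal C$, which gives the statement on simply connected domains.

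Suppose that all solutions in $\mathcal C$ with $\|u\|_\infty\ge N$ are nondegenerate. Then the Morse index is locally constant on this part of $\mathcal C$. Let $j$ be its maximum on the compact set $\mathcal C\cap\{\|u\|_\infty=N\}$. The solutions in $\mathcal C$ with $\|u\|_\infty\ge N$ and index greater than $j$ form a proper subset of $\mathcal C$ which is both open and closed. By (i) it is nonempty. This contradicts the connectedness of $\mathcal C$.
\end{proof}

\section{Appendix}

\subsection{Properties of the nonlinearity}

\begin{lemma}\label{prop-f}
With the notation of Section \ref{mass}, the following hold.
\begin{itemize}
\item[(P1)] $\ka(t)\le\ka(t')\,(g(t')/g(t))^2$ for $t\le t'$, and $cg^{-2}\le\ka\le Cg^{-\eta'}$.
\item[(P2)] $f\le Ce^g$, $F\le C(\ka f+1)$, and $F/(\ka f)\to1$ at infinity.
\item[(P3)] As $t\to\infty$, we have $\ka'(t)\to0$ and, locally uniformly in $v\in\R$,
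\[
\frac{\ka(t+\ka(t)v)}{\ka(t)}\to1,\qquad g(t+\ka(t)v)-g(t)\to v .
\]
Hence, for $L>0$ and all $t\ge0$, $\ka(t)\le C_L\,\ka(t+L\ka(t))$ and $g(t+L\ka(t))\le g(t)+C_L$.
\item[(P4)] If $t,t'\to\infty$ and $\zeta=g(t')/g(t)$ stays in a compact subset of $(0,\infty)$, then
\[
\frac{\ka(t')}{\ka(t)}=\zeta^{-\eta}+o(1),\qquad\frac{t-t'}{\ka(t)g(t)}=\int_\zeta^1s^{-\eta}\,ds+o(1).
\]
\end{itemize}
\end{lemma}

\begin{proof}
On $[t_0,\infty)$ we have $d\log\ka=-\frac{gg''}{(g')^2}\,d\log g$ and $dt=\ka\,dg$. Integrating these relations gives (P1) and (P4). Next, $|\ka'|=g''/(g')^2\le2/g\to0$. This gives the limit of the ratio in (P3), and then
\[
g(t+\ka(t)v)-g(t)=\int_0^v\frac{\ka(t)}{\ka(t+\ka(t)s)}\,ds\to v .
\]
The uniform bounds in (P3) follow by continuity on bounded intervals. Finally, $(\ka f)'=(1+\ka')f$ for $t>t_0$, so (P2) follows from l'H\^opital's rule.
\end{proof}

\subsection{Quoted results}
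The first statement is due to Chen--Li (\cite{ChLi}) for $\beta=0$ and to Prajapat--Tarantello (\cite{PT}) for $\beta>0$. The solutions in it are locally bounded by \cite{BM}.

\begin{proposition}\label{classif}
Let $0\le\beta<2$, and let $w$ be a distributional solution of $-\D w=|y|^{-\beta}e^w$ in $\R^2$ with $\int|y|^{-\beta}e^w<\infty$. Then $w(y)-\beta\log|y|=V_{2-\beta}((y-y_0)/\ell)-2\log\ell$ for some $\ell>0$ and $y_0\in\R^2$. If $\beta>0$, then $y_0=0$.
\end{proposition}

The next one comes from the moving plane argument of \cite{FLN}. It is stated in this form in \cite[Section 2]{MMT}.

\begin{proposition}\label{boundary}
Let $\Om\subset\R^2$ be smooth and bounded. There is $\delta>0$, depending only on $\Om$, such that for every nonnegative nondecreasing $f\in C^1$, every solution $u$ of \eqref{dir} and every $x\in\pa\Om$, the function $t\mapsto u(x-t\mathbf n(x))$ is increasing on $[0,\delta]$.
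\end{proposition}

The last one is the planar case of a theorem of Grigor'yan, Netrusov and Yau (\cite{GNY}).

\begin{proposition}\label{annuli}
There is $c>0$ with the following property. For every finite nonatomic Radon measure $\nu$ on $\R^2$ and every $j\ge1$, there are annuli $A_i=\{s_i\le|x-y_i|<S_i\}$, $i=1,\dots,j$, with $s_i\ge0$, such that $\nu(A_i)\ge c\,\nu(\R^2)/j$ and the annuli $2A_i=\{s_i/2\le|x-y_i|<2S_i\}$ are pairwise disjoint.
\end{proposition}

\end{document}
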